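\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{example}[subsection]{Example}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{proposition}[subsection]{Proposition}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\sO{\mathcal{O}}
\def\sP{\mathcal{P}}
\def\sL{\mathcal{L}}
\def\v#1{{\bf #1}}
\def\is{\equiv}
\def\md#1{\ ({\rm mod}\ #1)}
\def\eps{\varepsilon}

\title[Supercongruences and monodromy]{Supercongruences and monodromy:
a Siegel--Shidlovskii theorem modulo prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper is about the converse to the known constructions of supercongruences.
We consider solutions modulo $p^k$ of differential equations of geometric type, such as truncated
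periods and Frobenius matrices. For all but $H^\eps$ integer parameters of size at most $H$, we show that
a supercongruence of bounded degree can hold for almost all primes only if, for a set of primes of
upper density close to $1$, it is the specialization of a congruence between functions.
In the last sections we deduce a period conjecture for crystalline Frobenius in bounded degree for almost all fibres
of symplectic families, and we show that common fixed points of excellent Frobenius lifts are rare.
\end{abstract}

\maketitle

\section{Introduction}
We start from the setting of Beukers and Vlasenko \cite{BV23}. Let $g(\v x)$ be a completely
symmetric Laurent polynomial, for instance the hypercubic polynomial
$g=(x_1+1/x_1)\cdots(x_n+1/x_n)$, and let $F(t)$ be the generating series of the constant terms
of its powers. For almost all primes $p$, by which we always mean all but finitely many,
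there is an \emph{excellent Frobenius lift} $t\mapsto t^\sigma$. For this lift the expansion coefficients
$\alpha_{\v u}(t)$ of $1/(1-tg)$ satisfy
\begin{equation}\label{excellent}
\alpha_{p\v u}(t)\is\frac{F(t)}{F(t^\sigma)}\,\alpha_{\v u}(t^\sigma)\md{p^2}.
\end{equation}
This is a congruence between functions. It turns into a supercongruence for a single rational function
$1/(1-ag)$ when $t^\sigma(a)\is a\md{p^2}$. The values of $a$ where this is known or expected to happen
for many primes are cusps, points with complex multiplication \cite[\S8]{BV23} and rank two
attractors \cite{Fu26}. The pattern is believed to be general. Roberts and Rodriguez Villegas \cite{RR18}
trace hypergeometric supercongruences back to splittings of motives, and Rosen \cite{Ro17,Ro18}
conjectures that supercongruences are governed by motivic Galois groups.

If this is the only mechanism, then at a typical parameter there should be no supercongruences
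apart from those which hold along the whole family. Statements of this kind belong to
transcendence theory, and few are known. Modulo $p$ there are the algebraicity theorems of
\cite{CC85,An04,Bo01} and results on particular numbers such as traces of Frobenius \cite{LZ25,MS26}.
Modulo $p^2$ the simplest test is to show that $a^p\is a\md{p^2}$ fails for infinitely many $p$.
Silverman \cite{Si88} deduced this from the $abc$ conjecture. Very recently Bachmann \cite{Ba26} proved it for $a=2$,
following a method of Matsusaka \cite{Ma26}; see also \cite{NW26}. That proof ends
in a numerical inequality which is particular to the number $2$.

Here we prove a converse theorem for all systems of geometric type and all powers of $p$, at the price of
a very thin set of exceptional parameters. A \emph{horizontal sequence modulo $p^k$}
consists of vectors $u_p(t)$ of rational functions of degree $O(p)$, one for almost every prime,
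with $u_p'\is Au_p\md{p^k}$ for a fixed $G$-system $u'=Au$ over $\Q(t)$. The precise definition is
in Section~\ref{sec:horizontal}. Among the entries of $u_p$ one can put the truncations of $F(t)$, or of any
diagonal of a rational function, at $t^p,t^{2p},\ldots$, the entries of Frobenius matrices, the function $t^p$,
the prime $p$ itself, and arbitrary constants $c_p\in\Z_p$ such as Hecke eigenvalues.
Our main result is Theorem~\ref{main}. It has the following consequence.

\begin{theorem}\label{lifting}
Let $(u_p)$ be a horizontal sequence modulo $p^k$, let $d\ge1$ and $\eps>0$. There is $\delta>0$ such that
for large $H$ all but $H^\eps$ of the integers $|a|\le H$ have the following property.
Every polynomial $P$ over $\Q$ of degree at most $d$ is the value at $t=a$ of a polynomial $P_t$, with
algebraic functions in $\Q[[t-a]]$ as coefficients, such that the implication
\[
P(u_p(a))\is0\md{p^k}\quad\Longrightarrow\quad P_t(u_p(t))\is0\md{p^k,\,(t-a)^p}
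\]
holds outside a set of primes of lower density less than $H^{-\delta}$.
\end{theorem}

The model for this statement is Beukers' version of the Siegel--Shidlovskii theorem \cite{Be06},
by which relations between values of $E$-functions lift to relations between the functions. Note that $P$
may depend on $a$ and that its height is not restricted. We shall see in Proposition~\ref{lift}
that a congruence lifts exactly when its conjugates under the connected monodromy group are also true.
So the theorem says that monodromy acts on supercongruences, as Rosen's Galois theory predicts.

Let us describe two applications. Consider a smooth projective family $X_t$ over an open
subset of the line over $\Q$. Put $M_a=H^w_{\rm dR}(X_a/\Q)$ and fix a lattice in this space. For almost all $p$
the crystalline Frobenius $\varphi_p(a)$ acts on the $p$-adic completion of the lattice. In a basis adapted to the
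Hodge filtration one has $\varphi_p(a)=\psi_p(a)\,{\rm diag}(p^{h_1},\ldots,p^{h_r})$, where $h_i$ are the Hodge degrees
and $\psi_p(a)$ is integral \cite{Maz73}. When $w$ is odd we choose the basis so that its $i$th and $j$th vectors are
orthogonal unless $h_i+h_j=w$. Then $\psi_p(a)$ lies in the symplectic group ${\rm Sp}(M_a)$.

\begin{theorem}\label{periods}
Let $d\ge1$ and $\eps>0$. There is $\delta>0$ such that for large $H$ all but $H^\eps$ of the
integers $|a|\le H$ have the following properties.
\begin{itemize}
\item[(i)] Let $E\subset M_a$ be a subspace which $\varphi_p(a)$ preserves modulo $p^{w+1}$ for a set of primes
of lower density at least $H^{-\delta}$. Then $E$ is stable under the connected monodromy group.
\item[(ii)] Suppose that $w$ is odd and that the monodromy is Zariski dense in ${\rm Sp}(M_a)$. Let $P$ be a polynomial over $\Q$
of degree at most $d$ with $P(\psi_p(a))\is0\md p$ for a set of primes of lower density at least $H^{-\delta}$.
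Then $P$ vanishes on ${\rm Sp}(M_a)$.
\end{itemize}
\end{theorem}

Part (ii) covers non-isotrivial families of elliptic curves and Lefschetz pencils of hypersurfaces of odd dimension.
For the fibres in question it determines all supercongruences of degree at most $d$. Indeed, for any $k$, a congruence
$\sum_{j<k}p^jP_j(\psi_p(a))\is0\md{p^k}$ holds for almost all $p$ only if every $P_j$ vanishes on ${\rm Sp}(M_a)$.
This is the part of degree at most $d$ of a period conjecture of the kind proposed in \cite{Ro18}.

The second application brings us back to \eqref{excellent}. The value $t^\sigma(a)$ is defined when
the Hasse--Witt determinants $hw^{(1)}(a)$ and $hw^{(2)}(a)$ of \cite{BV23} are units.

\begin{theorem}\label{fixed}
Consider the hypercubic family with $n\ge2$ and let $\eps>0$. There is $\delta>0$ such that for large $H$
and all but $H^\eps$ of the integers $|a|\le H$, the primes with
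\[
hw^{(1)}(a),\ hw^{(2)}(a)\in\Z_p^\times\quad\text{and}\quad t^\sigma(a)\not\is a\md{p^2}
\]
have upper density greater than $1-H^{-\delta}$.
\end{theorem}

In the same way, all but $H^\eps$ of the integers $|a|\le H$ have infinitely many non-Wieferich primes,
see Section~\ref{sec:simple}.

The proof of the main theorem rests on an integer determinant whose rank drops modulo many primes.
This principle is also behind \cite{Ma26,Ba26} and the argument explained in \cite{Bk26}, and the use of
Taylor coefficients along formal leaves goes back to \cite{CC85,An04,Bo01}. To avoid any numerical condition
we work with many parameters at once. Each congruence which does not lift yields one equation of degree $O(p)$ modulo $p$.
An $l$-tuple of parameters yields $l$ equations over a base of dimension $l$, which is just too few. However, among
$H^\eps$ integers there are many tuples with the same sum. From them we obtain $l$ equations over a base of
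dimension $l-1$, and then the determinant has more prime factors than its size allows. The determinant is treated
in Section~\ref{sec:det} and the base is constructed in the Appendix.

The method has clear limits. It does not decide whether a given parameter is exceptional, the degree $d$ has to be
fixed in advance, and it bounds only the lower density of the primes where a congruence holds by accident.
On the other hand the bound $H^\eps$ cannot be replaced by a fixed power of $\log H$, see Remark~\ref{sharp}.

\section{Horizontal sequences}\label{sec:horizontal}
Fix a non-zero polynomial $\Delta\in\Z[t]$ divisible by $t$. We write $\sO=\Q[t,1/\Delta]$,
$U=\{t\in\C\;|\;\Delta(t)\ne0\}$ and $\theta=t\frac{d}{dt}$. For a matrix $A\in\sO^{r\times r}$ define $A_j\in\sO^{r\times r}$
by requiring that $u^{(j)}=j!\,A_ju$ for all solutions of $u'=Au$.

\begin{definition}\label{G-system}
We call $u'=Au$ a \emph{$G$-system} if there are constants $C,e$ and integers $1\le q_j\le C^j$ such that
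$q_j\Delta^{ei}A_i$ has entries in $\Z[t]$ for all $i\le j$.
\end{definition}

This is Galochkin's condition. We use the following standard facts, for which we refer to \cite[Ch.~IV--VI]{An89}
and \cite{DGS94}. The class of $G$-systems is closed under duals, tensor products, subquotients and extensions.
It contains all Gauss--Manin connections and, by the theorem of the Chudnovskys, the minimal differential
equation of any $G$-function. All singularities of a $G$-system are regular.

\begin{definition}[{\bf horizontal sequence}]\label{horizontal}
Let $u'=Au$ be a $G$-system and $k\ge1$. A \emph{horizontal sequence modulo $p^k$} consists of column vectors
$u_p=s_p/\Delta^{e_p}$ with $s_p\in\Z_p[t]^r$, given for almost all $p$, such that
\begin{itemize}
\item[(a)] $u_p'\is Au_p\md{p^k}$,
\item[(b)] $\deg s_p\le cp$ and $0\le e_p\le cp$ for an integer $c$ independent of $p$.
\end{itemize}
\end{definition}

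Any sequence of constants $c_p\in\Z_p$ is horizontal. Direct sums and tensor products of horizontal sequences are
horizontal. In particular the monomials of degree at most $d$ in the entries of $u_p$ form a horizontal sequence,
so that it suffices to study linear congruences.

\begin{example}[{\bf truncations}]
Let $F\in\Z[1/N][[t]]$ be a $G$-function, for instance a diagonal of a rational function, and let $F_{mp}$ be the sum of its
terms of degree less than $mp$. Let $\sL\in\Z[t][\theta]$ be the minimal operator of $F$ and $e$ its degree in $t$.
Then $\sL F_{mp}$ is a $\Z[1/N]$-linear combination of $t^{mp},\ldots,t^{mp+e-1}$. Hence
\[
\theta^k(\theta-1)^k\cdots(\theta-e+1)^k\sL\,F_{mp}\is0\md{p^k}.
\]
The operator on the left defines a $G$-system. So $F_{mp}$ and its first few $\theta$-derivatives
form a horizontal sequence modulo $p^k$.
\end{example}

\section{Accidental congruences}\label{sec:accidental}
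We now fix a horizontal sequence $(u_p)$ modulo $p^k$. For $a\in U$ let $Y_a(t)$ be the fundamental matrix of $u'=Au$
with $Y_a(a)=1$. Continuation along a loop in $U$ replaces $Y_a$ by $Y_a\gamma$ with a constant matrix $\gamma$.
The identity component of the Zariski closure of these matrices is the \emph{connected monodromy group} $G_a$.

Suppose that $a$ is rational. Since the singularities are regular, the Zariski closure is the differential Galois group, that is,
the stabilizer of the ideal of relations over $\C(t)$ between the entries of $Y_a$. These entries lie in $\Q[[t-a]]$,
so $G_a$ is defined over $\Q$. For a row vector $\xi\in\Z^r$ the span of the orbit $\xi G_a$ is therefore defined over $\Q$.
We denote its lattice of integer vectors by $V(a,\xi)$.

\begin{definition}[{\bf accidental congruence}]
A congruence $\xi u_p(a)\is0\md{p^k}$ is called \emph{accidental} if $\xi'u_p(a)\not\is0\md{p^k}$ for some $\xi'\in V(a,\xi)$.
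The set of primes for which the congruence holds and is accidental is denoted by $\sP(a,\xi)$.
\end{definition}

For almost all $p$ the Taylor coefficients of $Y_a^{\pm1}$ of order less than $p$ are $p$-integral. Repeated differentiation of
Definition~\ref{horizontal}(a) gives $u_p^{(j)}\is j!A_ju_p\md{p^k}$. Hence for almost all $p$ we have
\begin{equation}\label{transport}
u_p(t)\is Y_a(t)u_p(a)\md{p^k,\,(t-a)^p}.
\end{equation}

\begin{proposition}\label{lift}
Let $a\in U\cap\Q$ and $\xi\in\Z^r$. There is a vector $\xi(t)\in\Q[[t-a]]^r$ of algebraic functions with $\xi(a)=\xi$
such that for almost all $p$ the following are equivalent:
\begin{itemize}
\item[(i)] the congruence $\xi u_p(a)\is0\md{p^k}$ holds and is not accidental;
\item[(ii)] $\xi(t)u_p(t)\is0\md{p^k,\,(t-a)^p}$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume $\xi\ne0$. Let the rows of $B$ be a basis of $V(a,\xi)$ and write $\xi=\beta B$. Choose a maximal square
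submatrix $Q(t)$ of $BY_a^{-1}$ which is invertible at $a$, and put
\[
\xi(t)=\beta\,Q(a)\,Q(t)^{-1}BY_a(t)^{-1}.
\]
The matrix $Q^{-1}BY_a^{-1}$ depends only on the row space of $BY_a^{-1}$, so it is invariant under $G_a$.
By differential Galois theory its entries are algebraic functions.

The Taylor coefficients of $\xi(t)Y_a(t)$ lie in $V(a,\xi)\otimes\Q$, and for almost all $p$ those of order less than $p$ are $p$-integral.
Their span contains $\xi$. It is stable under the monodromy matrices in $G_a$, because the corresponding loops do not change $\xi(t)$.
So this span is $V(a,\xi)\otimes\Q$. The equivalence now follows from \eqref{transport}.
\end{proof}

\section{The main theorem}\label{sec:main}
Densities of sets of primes are natural densities, and $\pi(X)$ is the number of primes up to $X$.

\begin{definition}
Let $0<\eta\le1$. We call $a\in U\cap\Q$ \emph{$\eta$-exceptional} if there is a set $\Xi\subset\Z^r$ with at most $1/\eta$ elements
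such that $\bigcup_{\xi\in\Xi}\sP(a,\xi)$ has lower density at least $\eta$.
\end{definition}

For integers $1\le b\le H$ we put $I(H,b)=U\cap\{j/b\;|\;j\in\Z,\ |j|\le H\}$.

\begin{theorem}\label{main}
Let $(u_p)$ be a horizontal sequence modulo $p^k$ and $\eps>0$. There is $\delta>0$ such that, for all large $H$ and all $1\le b\le H$,
at most $H^\eps$ points of $I(H,b)$ are $H^{-\delta}$-exceptional.
\end{theorem}

Summation over $b$ shows that at most $H^{1+\eps}$ rational numbers of height at most $H$ are $H^{-\delta}$-exceptional.
Theorem~\ref{lifting} follows from Theorem~\ref{main} and Proposition~\ref{lift}, applied to the monomials of degree at most $d$ in the entries of $u_p$.
Here and in later applications the zeros of $\Delta$ are absorbed by decreasing $\eps$.

We shall argue by contradiction. Thus $H$ runs through a sequence tending to infinity, and all objects except $(u_p)$,
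its $G$-system, $\eps$ and the dimensions $l,m$ may depend on $H$. We call a quantity \emph{small} if it is at most $H^{o(1)}$.

\begin{definition}[{\bf weighted hypersurface}]\label{weighted}
Let $l\ge2$. A \emph{weighted hypersurface} consists of an absolutely irreducible $f\in\Z[t_1,\ldots,t_l]$ and a probability measure $\nu$
on $I(H,b)^l$, for each $H$ in the sequence, with the following properties.
\begin{itemize}
\item[(a)] The degree of $f$ and the logarithm of its largest coefficient in absolute value are small.
\item[(b)] The support of $\nu$ lies in $W=\{\v t\in U^l\;|\;f(\v t)=0,\ \frac{\partial f}{\partial t_l}(\v t)\ne0\}$.
\item[(c)] For $\v a\in W$ the Zariski closure of the image of $\pi_1(W,\v a)\to\prod_i\pi_1(U,a_i)\to{\rm GL}_r^{\,l}$
contains $G_{a_1}\times\cdots\times G_{a_l}$.
\end{itemize}
We call it \emph{degenerate} if along some subsequence there are non-zero $\Theta\in\C[t_1,\ldots,t_{l-1}]$ for which
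$\deg\Theta$ and $1/\nu(\{\Theta=0\})$ are small.
\end{definition}

The theorem results from two propositions. The first one does not involve primes and is proved in the Appendix.
The second one is proved in the next section.

\begin{proposition}\label{construct}
Let $m>4/\eps$. Let $S\subset I(H,b)$ have at least $H^\eps$ elements and let $\Gamma_0\subset S^m$ be such that $(\#S)^m/\#\Gamma_0$ is small.
After passing to a subsequence and permuting the coordinates, there is a non-degenerate weighted hypersurface $(f,\nu)$ with $l\le m$
such that $\nu$ is supported in the projection of $\Gamma_0$ to the first $l$ coordinates.
\end{proposition}

When a vector $\xi_a\in\Z^r$ is given for each coordinate $a$ of a tuple $\v a$, we write $\sP(\v a)=\bigcap_i\sP(a_i,\xi_{a_i})$.

\begin{proposition}\label{degenerate}
Let $(f,\nu)$ be a weighted hypersurface, let vectors $\xi_a$ be given, and let $0<\eta\le1$ with $1/\eta$ small. Suppose that for each $H$
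there are arbitrarily large integers $X$ such that
\begin{equation}\label{many-primes}
\#\{p\le X\;|\;p\in\sP(\v a)\}\ge\eta\,\pi(X)
\end{equation}
for all $\v a$ in the support of $\nu$. Then $(f,\nu)$ is degenerate.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose the theorem fails for some $\eps$. Then along a sequence of $H$ there are $\eta_0$ with $1/\eta_0$ small and a set $S\subset I(H,b)$
of more than $H^\eps$ points which are $\eta_0$-exceptional. Let $\Xi_a$ be the set of vectors attached to $a\in S$. Fix $m>4/\eps$ and
put $\eta=\frac12(\eta_0^2/2)^m$.

Fix $H$ and let $X$ be large. For each $a\in S$ there is $\xi_a\in\Xi_a$ such that $\sP(a,\xi_a)$ contains a proportion at least $\eta_0^2/2$
of the primes up to $X$. By H\"older's inequality the proportion of these primes in $\sP(\v a)$, averaged over $\v a\in S^m$, is at least $2\eta$.
So the set $\Gamma_0$ of $\v a\in S^m$ which satisfy \eqref{many-primes} has at least $\eta(\#S)^m$ elements.
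There are finitely many possibilities for $(\xi_a)$ and $\Gamma_0$, and we choose one which occurs for arbitrarily large $X$.

Proposition~\ref{construct} now gives a non-degenerate weighted hypersurface. Omitting coordinates of $\v a$ can only enlarge $\sP(\v a)$,
so this contradicts Proposition~\ref{degenerate}.
\end{proof}

\section{The determinant}\label{sec:det}
In this section we prove Proposition~\ref{degenerate}. We may assume $H\ge6$. Put
\[
C_1=2(l+1)^{rl}(1+lc)^{l-1},\quad
L=\Big\lceil\frac{10\log H}{\eta}\Big\rceil,\quad
D=\Big\lceil\frac{4k^lC_1L^{l-1}}{\eta}\Big\rceil,\quad
\mu_0=\binom{D+rl}{rl}.
\]
The numbers $L,D,\mu_0$ are small. One more small number $K\ge1$, independent of $X$, will be chosen in Step~3.
We keep $H$ fixed, let $X$ tend to infinity through the values in \eqref{many-primes}, and set
\[
N=\lfloor X/L\rfloor,\qquad T=\lceil N/K\rceil.
\]
The symbol $O_H(1)$ denotes a quantity which is bounded as $X\to\infty$. Only primes $p>T$ will occur,
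so they avoid any finite set which depends on the data attached to $H$. The proof has four steps.
\smallskip

{\bf Step 1}. \emph{The leaves and their Hilbert function.}

Let $\v x=(x^{(1)},\ldots,x^{(l)})$, where each $x^{(i)}$ is a row of $r$ variables. At a point $\v a$ in the support of $\nu$
the functions $z_i=t_i-a_i$ with $i<l$ are local coordinates on $W$. The substitution
\[
x^{(i)}\mapsto\xi_{a_i}Y_{a_i}(t_i)^{-1},\qquad i=1,\ldots,l,
\]
followed by expansion in $\v z=(z_1,\ldots,z_{l-1})$, is a ring homomorphism $\lambda_{\v a}$ from $\Q(W)[\v x]$ to the fraction field of $\Q[[\v z]]$.

We claim that the support of $\nu$ has a non-empty subset $\Gamma$ such that, with $J=\bigcap_{\v a\in\Gamma}\ker\lambda_{\v a}$,
\begin{equation}\label{robust}
\nu(\{\v a\in\Gamma\;|\;\lambda_{\v a}(P)\ne0\})\ge\frac1{2\mu_0}\quad\text{for all $P\notin J$ of degree at most $D$ in $\v x$.}
\end{equation}
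Start with the whole support. If some $P$ violates \eqref{robust}, remove the points where $\lambda_{\v a}(P)\ne0$.
This costs measure less than $1/(2\mu_0)$ and enlarges the part of $J$ of degree at most $D$. That part is a subspace of a $\Q(W)$-vector space of dimension $\mu_0$.
So the process stops after at most $\mu_0$ steps, and the claim follows.

Let $\mu(D')$ be the $\Q(W)$-dimension of the polynomials of degree at most $D'$ modulo $J$. It is positive and counts the standard monomials
$\v x^\beta$ of degree at most $D'$ for a graded monomial order. Divisors of standard monomials are standard. Hence the map
$\beta\mapsto\lfloor\beta/(l+1)\rfloor$ shows that $\mu((l+1)D)\le(l+1)^{rl}\mu(D)$.

We say that $P\in\Q[\v t,\v x]$ has \emph{type} $(N',D')$ if its degree is at most $N'$ in $\v t$ and at most $D'$ in $\v x$.
Let $h(N',D')$ be the $\Q$-dimension of these polynomials modulo $J$. For fixed $D'$ this is the Hilbert function of a finitely generated
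module of rank $\mu(D')$ over $\Q[\v t]/(f)$. Therefore
\[
h(N',D')\sim\mu(D')\,\deg f\,\frac{(N')^{l-1}}{(l-1)!}\quad\text{as }N'\to\infty.
\]
Write $h=h(N,D)$. Since $X/N\to L$, we get for large $X$ that
\begin{equation}\label{growth}
h(N+lcDX,(l+1)D)\le C_1(DL)^{l-1}h.
\end{equation}

Choose $h$ monomials of type $(N,D)$ which are independent modulo $J$. Let $\mathcal M$ be the matrix with one column for each such monomial $P$,
which lists the Taylor coefficients of order less than $T$ of $\lambda_{\v a}(P)$ for all $\v a\in\Gamma$.
Each row belongs to a point $\v a$. The entries are $p$-integral for $p>T$.
\smallskip

{\bf Step 2}. \emph{Let $T<p\le X$. The rows of $\mathcal M$ which belong to points $\v a$ with $p\in\sP(\v a)$ have rank at most $\eta h/4$ modulo $p$.}

For such a point let $j_i$ be the least $p$-adic order of $\xi'u_p(a_i)$ with $\xi'\in V(a_i,\xi_{a_i})$. The congruences are accidental, so $0\le j_i<k$.
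Fix one of the $k^l$ possible vectors $(j_1,\ldots,j_l)$ and let $\Gamma'$ be the set of points which have this vector.

Let $\Z[G_a]$ be the coordinate ring of the closure of $G_a$ in ${\rm GL}_r$ over $\Z$. It has no torsion. As $G_a$ is geometrically irreducible, its reduction
$\F_p[G_a]$ is a domain for almost all $p$. Put
\[
R=\prod_{\v a\in\Gamma'}\Z[G_{a_1}]\otimes\cdots\otimes\Z[G_{a_l}]\otimes\Z_p[\v z]/(\v z)^T.
\]
Define $\rho:\Q_p[\v t,\v x]\to R[1/p]$ in the same way as the maps $\lambda_{\v a}$, but with
\[
x^{(i)}\mapsto\xi_{a_i}\gamma_i\,Y_{a_i}(t_i)^{-1},
\]
where $\gamma_i$ is the generic matrix of $G_{a_i}$. Monomials are mapped into $R$, and at $\gamma_1=\cdots=\gamma_l=1$ we recover the rows of $\mathcal M$
which belong to $\Gamma'$. An identity $\lambda_{\v a}(P)=0$ can be continued along all loops in $W$. By Definition~\ref{weighted}(c) it follows that $\rho$ vanishes on
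$J\cap\Q[\v t,\v x]$. Hence the polynomials of type $(N',D')$ have an image of dimension at most $h(N',D')$ over $\Q_p$.

Consider the polynomials
\[
\sigma_i=p^{-j_i}\,x^{(i)}s_p(t_i),\qquad i=1,\ldots,l,
\]
which have type $(cp,1)$. Write $\xi_{a_i}\gamma_i$ as a combination of a basis of $V(a_i,\xi_{a_i})$. The coefficients are linearly independent functions on $G_{a_i}$,
and for almost all $p$ they are $p$-integral and remain independent modulo $p$. By the choice of $j_i$ the function
\[
\phi_i=p^{-j_i}\,\xi_{a_i}\gamma_i\,u_p(a_i)
\]
is therefore $p$-integral and non-zero in $\F_p[G_{a_i}]$. Its value at $\gamma_i=1$ is divisible by $p^{k-j_i}$, hence by $p$.
From \eqref{transport} we see that $\rho(\sigma_i)\in R$ and that, in the factor belonging to $\v a$,
\[
\rho(\sigma_i)\is\Delta(t_i)^{e_p}\phi_i\md p.
\]
Here $\Delta(t_i)$ is a unit, and $\phi_1,\ldots,\phi_l$ are non-zero divisors in different tensor factors. So
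$\rho(\sigma_1),\ldots,\rho(\sigma_l)$ is a regular sequence in $\bar R=R/pR$. Let $\mathfrak a$ be the ideal it generates.
Evaluation at $\gamma_1=\cdots=\gamma_l=1$ vanishes on $\mathfrak a$.

Let $\tau$ be the rank modulo $p$ of the rows which belong to $\Gamma'$. Then there are monomials $P_1,\ldots,P_\tau$ of type $(N,D)$ whose images in
$\bar R/\mathfrak a$ are independent over $\F_p$. The sequence is regular, so the graded ring $\bigoplus_s\mathfrak a^s/\mathfrak a^{s+1}$ is the polynomial ring
over $\bar R/\mathfrak a$ in the classes of the $\rho(\sigma_i)$. It follows that the $\tau D^l$ elements
\[
\rho(P_s\,\sigma_1^{\beta_1}\cdots\sigma_l^{\beta_l}),\qquad 1\le s\le\tau,\quad0\le\beta_i<D,
\]
are independent in $\bar R$. As $R$ has no torsion, they are independent over $\Q_p$. They come from polynomials of type $(N+lcDX,(l+1)D)$, so \eqref{growth} gives
\[
\tau D^l\le C_1(DL)^{l-1}h.
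\]
By the choice of $D$ this means $k^l\tau\le\eta h/4$. Summation over $(j_1,\ldots,j_l)$ completes Step 2.
\smallskip

{\bf Step 3}. \emph{For large $X$ there is $P\notin J$ of type $(N,D)$ such that $\lambda_{\v a}(P)\in(\v z)^T$ for all $\v a\in\Gamma$.}

We first bound the rows of $\mathcal M$. Near $\v a$ we have $t_l=a_l+y(\v z)$ on $W$, where $y$ solves
\[
b^{\deg f}f(a_1+z_1,\ldots,a_{l-1}+z_{l-1},a_l+y)=0.
\]
This equation has integer coefficients of size $\exp(H^{o(1)})$, and the coefficient $e$ of $y$ is non-zero. Hence $y(e^2\v z)\in\Z[[\v z]]$.
The distance from $a_i$ to the zeros of $\Delta$ is at least $H^{-O(1)}$ by Liouville's inequality. By the implicit function theorem there is a radius $\varrho\le1$, with
$\log(1/\varrho)$ small, such that on the closed polydisc $|z_i|\le\varrho$ all $t_i$ and all $Y_{a_i}(t_i)^{-1}$ are holomorphic and $|t_i|\le2H$.

Let $q_j\le C^j$ be the integers of Definition~\ref{G-system} for the dual system. For $j\le T$ the denominator of the $j$th Taylor coefficient of $Y_{a_i}^{-1}$
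divides $q_T$ times the $j$th power of an integer of size $H^{O(1)}$. So there is a positive integer $B$, with $\log B$ small, such that after the substitution $\v z\mapsto B\v z$
the series $bt_i$ and $q_TY_{a_i}(t_i)^{-1}$ have integer coefficients in degrees less than $T$.

Multiply the rows which belong to $\v a$ by $b^Nq_T^DB^T$. Their entries become integers, and by Cauchy's estimate they are at most
\[
(2H^2)^N\,(C^DB/\varrho)^T\,O_H(1).
\]
The vectors $\xi_a$ enter only through the last factor. We choose a small $K\ge1$ which exceeds $\log(C^DB/\varrho)$ for all $\v a$.
Note that $KT\le N+K$.

Suppose that the integer matrix thus obtained has rank $h$, and let $\mathcal D\ne0$ be an $h\times h$ minor. We have $\log h=O_H(1)\log N$ and $1+\log2<\log H$.
So for large $X$,
\begin{equation}\label{upper}
\log|\mathcal D|\le3hN\log H\le\tfrac3{10}\,\eta hX.
\end{equation}
For $T<p\le X$ let $n_p$ be the number of rows of $\mathcal D$ which belong to points with $p\in\sP(\v a)$. By Step~2 we have ${\rm ord}_p\,\mathcal D\ge n_p-\eta h/4$.
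Since $T\le\eta X/10$, the prime number theorem gives $\pi(T)\le\eta\pi(X)/4$. With \eqref{many-primes} we find that
\[
\sum_{T<p\le X}{\rm ord}_p\,\mathcal D\ \ge\ h\big(\eta\pi(X)-\pi(T)\big)-\tfrac14\eta h\,\pi(X)\ \ge\ \tfrac12\eta h\,\pi(X).
\]
As $\pi(X)\log T\sim X$, this contradicts \eqref{upper}. So the columns of $\mathcal M$ are dependent, which is the assertion of Step 3.
\smallskip

{\bf Step 4}. \emph{Construction of $\Theta$.}

We use a Wronskian, as in Shidlovskii's lemma. Extend the derivations $\partial/\partial t_1,\ldots,\partial/\partial t_{l-1}$ of $\Q(W)$ to $\Q(W)[\v x]$ by
$dx^{(i)}=-x^{(i)}A(t_i)\,dt_i$. They commute with each $\lambda_{\v a}$. They define an integrable connection on the trivial bundle over $W$ of polynomials of degree at most $D$ in $\v x$,
which has rank $\mu_0$.

Take $P$ from Step~3. The $\Q(W)$-span of $P$ and its derivatives is stable under the connection, so it is the generic fibre of a flat subbundle $\mathcal N$.
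It has a basis $P_1,\ldots,P_s$ consisting of derivatives of $P$ of order less than $\mu_0$. We multiply them by a power of
$\frac{\partial f}{\partial t_l}\prod_i\Delta(t_i)$ which does not depend on $X$. They are then polynomials of type $(N+O_H(1),D)$.
Let $\Theta_1\in\Q[\v t]$ be an $s\times s$ minor of their coefficient matrix which is not divisible by $f$. Its degree is at most $\mu_0N+O_H(1)$.

Let $\Gamma_P$ be the set of $\v a\in\Gamma$ with $\lambda_{\v a}(P)\ne0$. Near such a point choose a horizontal frame of $\mathcal N$. Under $\lambda_{\v a}$ its elements
become constants, not all zero, and we may arrange that these are $1,0,\ldots,0$. The first coordinate of $P_i$ in this frame is then $\lambda_{\v a}(P_i)$,
which vanishes to order at least $T-\mu_0$. Hence $P_1\wedge\cdots\wedge P_s$, and with it $\Theta_1|_W$, vanishes at $\v a$ to order at least $T-\mu_0$.

The resultant $\Theta_2$ of $f$ and $\Theta_1$ with respect to $t_l$ is a non-zero polynomial in $t_1,\ldots,t_{l-1}$ of degree at most $\deg f\,\deg\Theta_1$.
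It lies in the ideal $(f,\Theta_1)$, so it vanishes to order at least $T-\mu_0$ at $(a_1,\ldots,a_{l-1})$ for all $\v a\in\Gamma_P$.
We now use a theorem of Waldschmidt and Skoda \cite[\S7.5]{Wa79}: if a non-zero polynomial of degree $d$ in $n$ variables vanishes to order $j$ on a finite set,
then this set lies on a hypersurface of degree at most $nd/j$. For large $X$ we obtain a non-zero $\Theta\in\C[t_1,\ldots,t_{l-1}]$ which vanishes on $\Gamma_P$ and has
\[
\deg\Theta\le l\,\mu_0K\deg f.
\]
This is small, and $\nu(\Gamma_P)\ge1/(2\mu_0)$ by \eqref{robust}. Thus $(f,\nu)$ is degenerate and Proposition~\ref{degenerate} is proved.\qed

\section{A simple example}\label{sec:simple}
The smallest system with infinite monodromy already gives a statement about Fermat quotients.

\begin{theorem}
Let $\eps>0$. There is $\delta>0$ such that for large $H$ and all but $H^\eps$ of the integers $|a|\le H$, the primes with
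$a^p\not\is a\md{p^2}$ have upper density greater than $1-H^{-\delta}$.
\end{theorem}

\begin{proof}
Let $u_p$ be the column with entries $t^p,\,pt^p,\,1$. Modulo $p^2$ the column $\theta u_p$ has entries $pt^p,\,0,\,0$.
So $(u_p)$ is horizontal modulo $p^2$, with
\[
Y_a(t)=\begin{pmatrix}1&\log(t/a)&0\\0&1&0\\0&0&1\end{pmatrix}.
\]
The congruence $a^p\is a\md{p^2}$ corresponds to $\xi=(1,0,-a)$. The orbit of $\xi$ consists of the vectors $(1,s,-a)$ with $s\in\C$, so $V(a,\xi)$ contains $(0,1,0)$.
If $p\nmid a$ then $pa^p\not\is0\md{p^2}$. Hence the congruence is accidental whenever it holds, and Theorem~\ref{main} applies.
\end{proof}

\begin{remark}\label{sharp}
Let $\ell_1,\ldots,\ell_s$ be distinct primes and append the constants $\ell_i^{p-1}$ to $u_p$. For $a=\prod_i\ell_i^{n_i}$ and almost all $p$ we have the accidental congruence
\[
a^{p-1}-1\is\sum_in_i(\ell_i^{p-1}-1)\md{p^2}.
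\]
So the number of $1$-exceptional integers up to $H$ can grow like any given power of $\log H$.
\end{remark}

\section{Smooth projective families}\label{sec:families}
In this section we prove Theorem~\ref{periods}. Choose $\Delta$ so that the family is smooth over $U$, and choose an $\sO$-basis of its $w$th de Rham cohomology.
Let $\nabla=\frac d{dt}-A$ be the Gauss--Manin connection. Its connected monodromy group $G_a$ acts on $M_a\otimes\C$ and is semisimple \cite[4.2.9]{De71}.
For a polynomial $P(Z,s)$ over $\Q$ in an $r\times r$ matrix $Z$ and one more variable $s$, we let $\langle P\rangle$ be the lattice of polynomials with integer coefficients
in the span of all $P(\gamma Z,s)$ with $\gamma\in G_a$.

\begin{theorem}\label{crystalline}
Let $d,k\ge1$ and $\eps>0$. There is $\delta>0$ such that for large $H$ all but $H^\eps$ of the integers $|a|\le H$ have the following property.
Take any set of at most $H^\delta$ polynomials $P$ of degree at most $d$. Then outside a set of primes of lower density less than $H^{-\delta}$ we have for each of them
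\begin{equation}\label{galois-action}
P(\varphi_p(a),p)\is0\md{p^k}\quad\Longrightarrow\quad Q(\varphi_p(a),p)\is0\md{p^k}\ \text{ for all }Q\in\langle P\rangle.
\end{equation}
\end{theorem}

\begin{proof}
For almost all $p$ the connection has an overconvergent Frobenius structure for the lift $t\mapsto t^p$, see \cite{Ber86}. Its matrix $\Phi_p(t)$ satisfies
\begin{equation}\label{frobenius-de}
\nabla\Phi_p=-pt^{p-1}\Phi_p\,A(t^p),
\end{equation}
and both $\Phi_p$ and $p^w\Phi_p^{-1}$ are integral. Kedlaya and Tuitman \cite[Theorem 2.1 and Corollary 2.6]{KT12} bound the pole order of $\Phi_p$ modulo $p^k$ at a singular point.
For almost all $p$, in a basis where $A$ has at most a simple pole with exponents $\lambda_i$, their bound is at most $(p+1)\max|\lambda_i|+(k+w)p$, and a change of basis
independent of $p$ adds $O(p)$. So modulo $p^k$ the entries of $\Phi_p$ have the shape required in Definition~\ref{horizontal}(b).
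The same is true for $B(t^p)$ with $B\in\sO^{r\times r}$, because
\[
\frac1{\Delta(t^p)}\is\sum_{j<k}\frac{(\Delta(t)^p-\Delta(t^p))^j}{\Delta(t)^{p(j+1)}}\md{p^k}.
\]
By \eqref{frobenius-de} the operator $t\nabla$ maps $\Phi_pB(t^p)$ to $p\,\Phi_p\cdot(\theta B-tAB)(t^p)$. Hence $(t\nabla)^k$ annihilates $\Phi_pB(t^p)$ modulo $p^k$.

Let $N_i$ be the matrix of $\nabla^i/i!$ in our basis. For almost all $p$ the formula for a change of Frobenius lift \cite[Lemma 2.4]{KT12} gives
\[
\varphi_p(a)\is\sum_{i<k}(a-a^p)^i\,\Phi_p(a)N_i(a^p)=\sum_{j<k}a^j\,\Phi_p(a)B_j(a^p)\md{p^k},
\]
where the matrices $B_j\in\sO^{r\times r}$ depend neither on $a$ nor on $p$.

Let $u_p$ consist of the constant $p$ and the entries of $(t\nabla)^i(\Phi_pB_j(t^p))$ for $0\le i,j<k$, taken modulo $p^k$. This is a horizontal sequence.
Apart from a trivial summand, its system is a sum of copies of the tensor product of $\nabla$ with the system $\theta^ky=0$.
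The latter has abelian monodromy, while $G_a$ is its own commutator group. So the connected monodromy group of the whole system contains $G_a$,
acting on all our matrices by left multiplication.

Now $P(\varphi_p(a),p)$ is congruent to a rational linear form in the monomials of degree at most $d$ in $u_p(a)$, and $\gamma\in G_a$ carries this form to the one
attached to $P(\gamma Z,s)$. Thus, up to finitely many primes, a failure of \eqref{galois-action} is an accidental congruence. We conclude by Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{periods}]
(i) Take $k=w+1$ and apply Theorem~\ref{crystalline} to the linear polynomials $\lambda Zv$, where $v$ runs through a basis of $E$ and $\lambda$ through a basis of its annihilator.
The hypothesis gives infinitely many primes for which all these congruences hold and satisfy \eqref{galois-action}.
The translates of the $\lambda$ span the annihilator of $E_0=\bigcap_{\gamma\in G_a}\gamma E$. So for such a large prime, $\varphi_p(a)$ maps the lattice of $E$ into the lattice of $E_0$
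modulo $p^{w+1}$. If $\dim E_0<\dim E$, there is a vector $v\not\is0\md p$ with $\varphi_p(a)v\is0\md{p^{w+1}}$.
This is impossible because $p^w\varphi_p(a)^{-1}$ is integral. Hence $E_0=E$.

(ii) A change of basis in $M_a$ does not affect degrees, so we may use the basis of the Introduction. Put
\[
P^*(Z,s)=s^{wd}\,P\big(Z\,{\rm diag}(s^{-h_1},\ldots,s^{-h_r})\big).
\]
This is a polynomial of degree at most $(w+1)d$, and $P^*(\varphi_p(a),p)=p^{wd}P(\psi_p(a))$. The map $P\mapsto P^*$ commutes with left translations.
By Theorem~\ref{crystalline} with $k=wd+1$, for infinitely many $p$ all polynomials in $\langle P\rangle$ vanish modulo $p$ at the symplectic matrix $\psi_p(a)$.
By the Nullstellensatz they have a common zero on ${\rm Sp}(M_a\otimes\C)$. As $G_a$ is the whole symplectic group, $P$ vanishes on it.
\end{proof}

\section{The excellent Frobenius lift}\label{sec:excellent}
We now prove Theorem~\ref{fixed}. Let $g$ be the hypercubic polynomial in $n\ge2$ variables and let $p>n$. The series $F(t)$ is annihilated by the hypergeometric operator
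\[
\sL=\theta^n-4^nt^2(\theta+1)^n,
\]
and we take $\Delta=t(1-4^nt^2)$. By \cite[Theorem 6.5]{BH89} the connected monodromy group of $\sL$ is ${\rm Sp}_n$ for even $n$ and ${\rm SO}_n$ for odd $n$.

Expand $1/(1-tg)=-\sum_{j\ge1}(tg)^{-j}$ as a power series in $x_1,\ldots,x_n$. For $Q\ge1$ the coefficient of $(x_1\cdots x_n)^Q$ is $-P_Q(t)$, where
\[
P_Q(t)=\sum_{0\le j<Q/2}\binom{2j-Q}{j}^nt^{2j-Q},
\]
compare \cite[Proposition 7.17]{BV23}. We have $P_1=t^{-1}$ and $P_2=t^{-2}$. With $\lambda=F(t)/F(t^\sigma)$, congruence \eqref{excellent} gives
$P_p\is\lambda/t^\sigma$ and $P_{2p}\is\lambda/(t^\sigma)^2$ modulo $p^2$.

We recall three more facts from \cite[\S7]{BV23}, in which $W(t)$ denotes the Wronskian defined there. The canonical coordinate satisfies $q^\sigma=q^p$ and $\theta\log q=W/F^2$.
Next, $\lambda\is hw^{(1)}\md p$. Finally $W(t)/W(t^\sigma)\is hw^{(2)}\md p$. The first fact gives
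$\theta(t^\sigma)/t^\sigma=p\,\lambda^{-2}\,W(t)/W(t^\sigma)$. We deduce that, modulo $p^2$,
\begin{equation}\label{three}
pP_p\is p\,t^{-p}hw^{(1)},\qquad P_{2p}\,\theta P_p-P_p\,\theta P_{2p}\is p\,t^{-3p}hw^{(2)},\qquad P_p\is t^\sigma P_{2p}.
\end{equation}
So all three conditions in Theorem~\ref{fixed} can be read off from $P_p$ and $P_{2p}$. Write $[y]$ for the column with entries $y,\theta y,\ldots,\theta^{n-1}y$.

\begin{lemma}\label{jets}
We have $\sL P_p\is\sL P_{2p}\is0\md{p^2}$. If $a\in\Z_p$ and $\Delta(a)\in\Z_p^\times$, then at $t=a$
\[
[P_p]\not\is0\md p\quad\text{and}\quad[P_p]\wedge[P_{2p}]\not\is0\md{p^2}.
\]
\end{lemma}

\begin{proof}
Let $Q$ be $p$ or $2p$ and write $P_Q=\sum_ec_et^e$. From the formula for $P_Q$ we get
\[
(e^2-Q^2)^nc_e=4^ne^n(e-1)^nc_{e-2}\quad\text{for all }e\in\Z.
\]
For $e\ne0$ the coefficient of $t^e$ in $\sL P_Q$ is therefore $c_e(e^{2n}-(e^2-Q^2)^n)/e^n$. It is divisible by $p^2$ if $p\nmid e$ and by $p^n$ if $p\mid e$.
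The constant term is $\pm4^nc_{-2}$, where $c_{-2}=0$ for $Q=p$ and $c_{-2}=p^n$ for $Q=2p$. This proves the first assertion.

Let $s$ be $1$ or $2$. Suppose that $y\in\Z_p[t,1/t]$ satisfies $\sL y\is0$ and $[y](a)\is0$ modulo $p^s$. Then all derivatives of $y$ at $a$ are divisible by $p^s$.
Since ${\rm ord}_p(j!)<s$ for $j<sp$, the reduction of $y$ modulo $p$ vanishes at $a$ to order at least $sp$.
This cannot happen if $t^{sp}y$ is a polynomial of degree less than $sp$ with constant term $1$.

With $s=1$ and $y=P_p$ we find that $[P_p](a)\not\is0\md p$. If the exterior product vanished modulo $p^2$, we would then have
$[P_{2p}-\beta P_p](a)\is0\md{p^2}$ for some $\beta\in\Z_p$. This is excluded by the case $s=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
By Lemma~\ref{jets} the vectors $p[P_p]$, $[P_p]$, $[P_{2p}]$ and $[P_p]\wedge[P_{2p}]$ together form a horizontal sequence modulo $p^2$.
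Fix an integer $a\in U$, and let $p$ be a large prime for which the conditions of the theorem fail. By \eqref{three} one of
\[
pP_p,\qquad P_{2p}\,\theta P_p-P_p\,\theta P_{2p},\qquad P_p-aP_{2p}
\]
vanishes modulo $p^2$ at $t=a$. In view of Theorem~\ref{main} it suffices to show that such a congruence is always accidental.

The group $G_a$ acts irreducibly on $\C^n$. If the first or the third congruence were not accidental, we would get $p[P_p]\is0$ or $[P_p]\is a[P_{2p}]$ modulo $p^2$ at $t=a$.
Both contradict Lemma~\ref{jets}.

The second congruence is given by a non-zero decomposable linear form $\xi$ on $\bigwedge^2\C^n$. By Lemma~\ref{jets} we have $[P_p]\wedge[P_{2p}]=p^s\omega$ at $t=a$, where $s\le1$ and
$\omega$ is non-zero and decomposable modulo $p$. If the congruence is not accidental, then $V(a,\xi)$ annihilates $\omega$ modulo $p$.
When $n=2$ or $n$ is odd, $\bigwedge^2\C^n$ is irreducible and this is absurd. When $n\ge4$ is even, $\bigwedge^2\C^n$ is the sum of an irreducible representation and the line
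of a non-degenerate invariant bivector. As $\xi$ is decomposable, it is not invariant. So the annihilator of $V(a,\xi)$ lies in this line, which for large $p$ contains no
non-zero decomposable element modulo $p$.
\end{proof}

\section{Appendix}
Here we prove Proposition~\ref{construct}. The main point is property (c) of Definition~\ref{weighted}. It can fail for an arbitrary hypersurface,
as the logarithm on $t_1t_2t_3=1$ shows. The next lemma says that an additive relation rules out such behaviour for a suitable set of coordinates.

\begin{lemma}\label{circuit}
Let $Z\subset\C^m$ be an irreducible subvariety of codimension $\kappa<m/4$ which meets $U^m$ and on which $t_1+\cdots+t_m$ is constant.
After permuting the coordinates there is $l\ge3$ such that $t_1,\ldots,t_l$ is a minimal algebraically dependent set of functions on $Z$, and such that
the irreducible relation $f$ between them satisfies Definition~\ref{weighted}(c).
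\end{lemma}

\begin{proof}
Let $\tilde U\to U$ be a connected finite \'etale cover on which the monodromy of $u'=Au$ has connected Zariski closure $G$. Take a smooth dense open subset of $Z\cap U^m$, and let
$\tilde Z$ be a component of its preimage in $\tilde U^m$. Denote its function field by $\mathcal K$ and its projections to $\tilde U$ by $\pi_i$.

The vectors $(c_i)\in\mathcal K^m$ with $\sum c_i\,dt_i=0$ form a space of dimension $\kappa$ which contains $(1,\ldots,1)$. It has a basis $c^{(1)},\ldots,c^{(\kappa)}$ of vectors with minimal
support, and these supports are minimal algebraically dependent sets. Call such a set $I$ \emph{logarithmic} if there are $1$-forms $\omega_i$ on $\tilde U$, not all zero and with at most simple poles on
the compactification, such that $\sum_{i\in I}\pi_i^*\omega_i=0$ on $\tilde Z$. We claim that one of the supports has at least three elements and is not logarithmic.

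Suppose not. Each $c^{(j)}$ with support of size at least three can then be scaled so that $c_i^{(j)}=\pi_i^*(\omega_{ij}/dt)$ with forms $\omega_{ij}$ as above.
Write $(1,\ldots,1)=\sum_j\beta_jc^{(j)}$ with $\beta_j\in\mathcal K$. At most $2\kappa$ indices lie in the supports of size one or two. For all other indices $i$ we have
\begin{equation}\label{one}
1=\sum_j\beta_j\,\pi_i^*(\omega_{ij}/dt).
\end{equation}
The corresponding $t_i$ generate a field of transcendence degree at least $m-3\kappa>\kappa$. So one of them is transcendental over $\C(\beta_1,\ldots,\beta_\kappa)$.
For this $i$ the fields $\pi_i^*\C(\tilde U)$ and $\C(\beta_1,\ldots,\beta_\kappa)$ are linearly disjoint over $\C$. Hence \eqref{one} shows that $1$ is a $\C$-linear combination of the functions $\omega_{ij}/dt$.
But these functions vanish at every point above $t=\infty$, where $dt$ has a pole of order at least two. This proves the claim.

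Let $I=\{1,\ldots,l\}$ be the set just found. We shrink $\tilde Z$ so that it maps into $W$. The kernel of $H^1(\tilde U^l,\Q)\to H^1(\tilde Z,\Q)$ is a mixed Hodge structure
whose types are among $(1,0)$, $(0,1)$, $(1,1)$. If it were non-zero, it would contain over $\C$ a non-zero class in $F^1$, that is, the class of a sum of logarithmic forms on the factors.
A logarithmic form on $\tilde Z$ with zero class is zero \cite[3.2.13--3.2.14]{De71}, so $I$ would be logarithmic. Hence the kernel is zero, and the image of $H_1(\tilde Z,\Z)$ has
finite index in $H_1(\tilde U^l,\Z)$.

Let $G'\subset G^l$ be the Zariski closure of the monodromy of $\tilde Z$. As $G$ is connected, we have shown that $G'$ maps onto $(G/[G,G])^l$.
Any $l-1$ of the coordinates are algebraically independent. So the corresponding map $\tilde Z\to\tilde U^{l-1}$ is dominant, and the image of the fundamental group has finite index.
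Therefore $G'$ maps onto the product of any $l-1$ factors. For $\gamma,\gamma'\in G$ it thus contains elements
\[
(\gamma,*,1,1,\ldots,1)\quad\text{and}\quad(\gamma',1,*,1,\ldots,1),
\]
whose commutator is $([\gamma,\gamma'],1,\ldots,1)$. The same holds for the other factors, so $G'\supset[G,G]^l$. We conclude that $G'=G^l$.
This gives (c) at one point of the connected variety $W$, and hence at all of them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{construct}]
Consider irreducible subvarieties $Z\subset\C^m$ of constant dimension, given along a subsequence, such that $t_1+\cdots+t_m$ is constant on $Z$, the degree of $Z$ is small, and
\begin{equation}\label{rich}
\#(Z\cap\Gamma_0)\ge(\#S)^mH^{-1-o(1)}.
\end{equation}
They exist, because $t_1+\cdots+t_m$ takes at most $2mH+1$ values on $\Gamma_0$. Choose them with the least possible dimension. By B\'ezout's theorem we then have the following.
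\begin{itemize}
\item[$(*)$] There is no subsequence along which a polynomial of small degree, not identically zero on $Z$, vanishes on a proportion $H^{-o(1)}$ of $Z\cap\Gamma_0$.
\end{itemize}
Indeed, one of the components of its zero set on $Z$ would again have small degree and satisfy \eqref{rich}.

Induction on the dimension and B\'ezout's theorem give $\#(Z\cap S^m)\le\deg Z\,(\#S)^{\dim Z}$. Comparison with \eqref{rich} shows that the codimension of $Z$ is at most $1/\eps$, which is less than $m/4$.
We apply Lemma~\ref{circuit}, and pass to a subsequence on which $l$ and the permutation are constant. We have $\deg f\le\deg Z$, and $f$ involves $t_l$.

By $(*)$, for large $H$ every polynomial in $t_1,\ldots,t_l$ of degree at most $\deg f$ which vanishes on $Z\cap\Gamma_0$ is a scalar multiple of $f$.
So the coefficients of $f$ span the solution space of a linear system with a small number of unknowns and integer entries at most $H^{\deg f}$.
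By Cramer's rule we can scale $f$ so that it lies in $\Z[t_1,\ldots,t_l]$ and satisfies Definition~\ref{weighted}(a).

Again by $(*)$, for large $H$ the polynomial $\partial f/\partial t_l$ is non-zero on at least half of $Z\cap\Gamma_0$. Let $\nu$ be the image of the uniform measure on this part under the projection to the first $l$
coordinates. Then $(f,\nu)$ is a weighted hypersurface. A non-zero polynomial in $t_1,\ldots,t_{l-1}$ does not vanish identically on $Z$, so $(*)$ shows that $(f,\nu)$ is not degenerate.
\end{proof}

\end{document}
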